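\documentclass[11pt,reqno,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\z}{\mathbf z}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\partial_x}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Global solutions of the stochastic Manakov equation\\ with application to the suppression of critical collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}
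\maketitle

\begin{abstract}
We study the one-dimensional Manakov system with the Stratonovich gradient noise that models polarization mode dispersion, and with a focusing or defocusing nonlinearity of power $1<p\le5$. For every positive noise intensity we prove global well-posedness in $L^2$ and persistence of $H^1$ regularity. For $p=3$ this settles the global existence problem left open by de Bouard and Gazeau. For $p=5$, which is mass-critical both with and without noise, solutions of arbitrary mass are almost surely global and scatter, although the deterministic focusing equation blows up. The proof has two parts. We first view the noise as an anti-symmetric rough driver and derive Strichartz estimates from a spectral gap for its tensor powers. We then combine these estimates with the continuity of the It\^o-Lyons map in an induction on the mass. A Wong-Zakai theorem and a support theorem follow.
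\end{abstract}

\noindent\textit{Mathematics Subject Classification (2020):} 60H15, 35Q55, 60L50, 60H50.

\noindent\textit{Keywords:} stochastic Manakov equation, rough paths, Strichartz estimates, regularization by noise.

\tableofcontents

\section{Introduction}

\subsection{Motivation}

Light travels through an optical fibre in two polarizations. Small defects make their group velocities differ along axes which vary at random, an effect known as polarization mode dispersion. Starting from the model of Wai and Menyuk \cite{WM}, and extending the linear analysis of Garnier and Marty \cite{GM}, de Bouard and Gazeau \cite{dBG} derived as a diffusion limit the \emph{stochastic Manakov equation}
\begin{equation}\label{SM}\tag{SM}
i\,du+\big(\dd^2u+\lambda|u|^{p-1}u\big)dt+i\sqrt\gamma\sum_{k=1}^3\sigma_k\dd u\circ dW^k=0,\qquad u_0=f,
\end{equation}
with $p=3$. Here $u\colon\R_+\times\R\to\C^2$, the process $W$ is a Brownian motion in $\R^3$, $\gamma>0$, and
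\[
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\sigma_2=\begin{pmatrix}0&-i\\i&0\end{pmatrix},\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}
\]
are the Pauli matrices. We allow any $\lambda\in\R$ and $1<p\le5$. Any non-zero real coefficient in front of $\dd^2u$ can be reduced to $1$ by rescaling and complex conjugation.

For $\gamma=0$ the picture is classical. Solutions are global if $p<5$ (see \cite{Ts}), and some of them blow up if $p=5$ and $\lambda>0$ \cite{Gl}. Global existence rests either on the conservation of energy or on Strichartz estimates. The noise destroys the first of these. It also obstructs the usual proof of the second: the Pauli matrices do not commute, so there is no Doss-Sussmann transformation and no formula for the kernel of the linear flow. For these reasons \cite[Theorem 1.2]{dBG} constructs only a local solution in $H^1$, and leaves global existence open even in the cubic case. The numerical analysis in \cite{Ga,BCD} is accordingly carried out with a truncated nonlinearity or up to a stopping time. The question of which powers permit blow-up is stated as open, and explored numerically, by Berg, Cohen and Dujardin \cite{BCD}. We are not aware of any later result on global existence for \eqref{SM}.

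We show that blow-up does not occur for any $p\le5$. At the endpoint $p=5$ this is an instance of regularization by noise. Debussche and Tsutsumi \cite{DT} proved global existence for the scalar quintic equation with white noise dispersion, following \cite{dBD10}; see \cite{CG} for a pathwise approach. Their noise changes the scaling and makes the quintic power subcritical. Other known mechanisms use a strong non-conservative noise \cite{SZZ} or a superlinear one \cite{BFMZ}. The noise in \eqref{SM} is linear, conserves the mass and may be arbitrarily weak. Moreover, the scaling
\begin{equation}\label{scaling}
u\mapsto \ell^{2/(p-1)}u(\ell^2t,\ell x),\qquad W\mapsto\ell^{-1}W_{\ell^2t}
\end{equation}
leaves $\gamma$ unchanged, so that $p=5$ remains critical.

Our starting point is the work of Gussetti and Hocquet \cite{GH} on the Landau-Lifshitz-Gilbert equation. They treat a non-commuting noise, without any transformation formula, as an \emph{anti-symmetric rough driver}. Tensor products of solutions are then driven by an anti-symmetric driver as well, and its leading part drops out of the energy estimates. In Fourier variables the noise in \eqref{SM} has this form, with the frequency in place of the space variable and $SU(2)$ in place of $SO(3)$. We apply the product formula to the linear flow at $n$ different frequencies and prove a spectral gap for the resulting driver. This yields a decay estimate in the mean. By anti-symmetry, the estimate is unaffected when an arbitrarily large deterministic path is added to the noise.

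That uniformity is the key to the critical case. If a solution is not small, then a fixed amount of its mass concentrates at some scale. We shift the noise, during a very short time, by a path which disperses this piece, and we keep the rest of the solution under control meanwhile. So with probability bounded below, the solution becomes a small perturbation of one with less mass. An induction in the spirit of Bourgain \cite{Bo} and the Markov property conclude the proof.

Several other ingredients are borrowed. The use of Strichartz estimates in the mean for adapted integrands comes from \cite{dBD10,DT}, and the truncation in the local theory from \cite{dBD99}. The path which gives the spectral gap is a frequency-selective pulse with an echo, familiar from magnetic resonance and ensemble control \cite{LK,BCR}. The dispersing path is modelled on the Lyot depolarizer and on the Rudin-Shapiro construction. Proposition \ref{pro:inverse} is a variant, adapted to our norms, of the inverse Strichartz theorems of \cite{CK,BV}.

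\paragraph{Organization of the paper}
Section \ref{sec:main} contains the setting and the main results. The linear estimates are proved in Section \ref{sec:linear}. Section \ref{sec:existence} gives the local theory and global existence for $p<5$, and Section \ref{sec:critical} treats $p=5$. The It\^o-Lyons map is studied in Section \ref{sec:WZ}. Two elementary lemmas are postponed to Appendix \ref{app}.

\subsection{Frequently used notations}

Functions on $\R$ take values in $\C^2$ unless the context says otherwise. We write $\|\cdot\|$ for the norm of $L^2$ and $\langle\cdot,\cdot\rangle$ for its complex inner product, which is linear in the first argument. Matrices carry the operator norm $|\cdot|$. The Fourier transform is unitary, and $m(D)$ is the multiplier with symbol $m(\xi)$. Constants $C,c>0$ may depend on $\gamma,\lambda,p$, and in Section \ref{sec:linear} on the number $n$ of frequencies.

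We set $F(u)=\lambda|u|^{p-1}u$ and $S(a,b)=L^p(a,b;L^{2p})$. On any time interval, H\"older's inequality gives
\begin{equation}\label{F}
\|F(u)\|_{L^1(L^2)}=|\lambda|\,\|u\|_S^p,\qquad
\|F(u)-F(v)\|_{L^1(L^2)}\le p|\lambda|\big(\|u\|_S^{p-1}+\|v\|_S^{p-1}\big)\|u-v\|_S .
\end{equation}

The process $W$ is an $(\F_t)$-Brownian motion on a filtered probability space with the usual conditions. A \emph{shift} is a deterministic Lipschitz path $h\colon\R_+\to\R^3$ which starts at $0$ and is eventually constant. We let $\PP^h$ be the measure with density
\[
\exp\Big(\gamma^{-1/2}\int_0^\infty\dot h\cdot dW-\frac1{2\gamma}\int_0^\infty|\dot h|^2dt\Big)
\]
with respect to $\PP$, and $\E^h$ its expectation. Under $\PP^h$ the process $W-\gamma^{-1/2}h$ is an $(\F_t)$-Brownian motion. In particular the increments of $W$ after time $s$ remain independent of $\F_s$. For a random variable $X\ge0$, the Cauchy-Schwarz inequality gives
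\begin{equation}\label{CM}
\E^hX\le\exp\Big(\frac1{2\gamma}\int_J|\dot h|^2dt\Big)(\E X^2)^{1/2}
\end{equation}
with $J=\R_+$. If $X$ depends only on the increments of $W$ in some interval, then $J$ can be taken to be that interval.

\section{Settings and main results}\label{sec:main}

\subsection{Rough drivers}

Fix $\alpha\in(\frac13,\frac12)$. Let $\mathscr C$ be the space of geometric rough paths over $\R^3$, that is, the closure of the lifts of smooth paths starting at $0$ for the $\alpha$-H\"older rough path metrics on compact intervals. It contains the Lipschitz paths starting at $0$. To $\z=(z,\mathbb Z)\in\mathscr C$ we associate
\[
G_{s,t}(\xi)=-i\xi\sum_k\sigma_k(z^k_t-z^k_s),\qquad
\mathbb G_{s,t}(\xi)=-\xi^2\sum_{k,l}\sigma_l\sigma_k\mathbb Z^{k,l}_{s,t}.
\]
For each $\xi\in\R$ this is an anti-symmetric rough driver on $\C^2\simeq\R^4$ in the sense of \cite{GH}. Its flow is the solution of the linear rough differential equation
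\begin{equation}\label{RDE}
dR^\z_t(\xi)=-i\xi\sum_k\sigma_kR^\z_t(\xi)\,d\z^k_t,\qquad R^\z_0(\xi)=I .
\end{equation}
We use the following standard facts, for which see \cite[Chapters 9, 10, 13, 17]{FV} and \cite{FH}.
\begin{itemize}
\item[(R1)] Equation \eqref{RDE} has a unique global solution, which is continuous in $(t,\xi,\z)$. For Lipschitz $z$ it is the solution of the ordinary differential equation.
\item[(R2)] Translation by a Lipschitz path is continuous on $\mathscr C$.
\item[(R3)] The Stratonovich lift $\mathbf B$ of $\sqrt\gamma W$ is the almost sure limit in $\mathscr C$ of the dyadic piecewise linear interpolations of $\sqrt\gamma W$, and its law has full support. For $\mathbf B$ and its translates by Lipschitz paths, \eqref{RDE} agrees with the Stratonovich equation.
\end{itemize}
The matrix $R^\z_t(\xi)$ belongs to $SU(2)$ for smooth $z$, hence for all $\z$ by (R1). We define
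\[
R^\z_{t,s}=R^\z_t(R^\z_s)^{-1},\qquad U^\z_{t,s}=e^{i(t-s)\dd^2}R^\z_{t,s}(D).
\]
The operators $U^\z_{t,s}$ are unitary on $L^2$ and on $H^1$, and $U^\z_{t,s}U^\z_{s,r}=U^\z_{t,r}$. By dominated convergence, $(t,s,\z,g)\mapsto U^\z_{t,s}g$ is continuous in both spaces. We omit the superscript when $\z=\mathbf B$. Then $U$ is the propagator of the linear part of \eqref{SM}, and $U_{t,s}$ depends only on the increments of $W$ in $[s,t]$.

\subsection{Notion of solution and main results}

We use the mild formulation, as in \cite{BCD}.

\begin{definition}
Let $f\in L^2$. A \emph{local solution} of \eqref{SM} consists of a stopping time $\tau>0$ and an adapted process $(u_t)_{t<\tau}$ such that, almost surely and for all $t<\tau$, we have $u\in C([0,t];L^2)\cap S(0,t)$ and
\begin{equation}\label{mild}
u_t=U_{t,0}f+i\int_0^tU_{t,s}F(u_s)\,ds .
\end{equation}
It is \emph{global} if $\tau=\infty$ almost surely.
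\end{definition}

Our first result is global well-posedness.

\begin{theorem}\label{thm:global}
Let $\gamma>0$, $\lambda\in\R$, $1<p\le5$ and $f\in L^2$. Then \eqref{SM} has a global solution $u$, and every local solution is a restriction of it. Moreover:
\begin{itemize}
\item[(i)] almost surely, $\|u_t\|=\|f\|$ for all $t\ge0$;
\item[(ii)] if $f_n\to f$ in $L^2$, then the solutions converge in probability in $C([0,T];L^2)\cap S(0,T)$ for every $T<\infty$;
\item[(iii)] if $f\in H^1$, then $u\in C(\R_+;H^1)$ almost surely.
\end{itemize}
\end{theorem}

In particular, the maximal time in \cite[Theorem 1.2]{dBG} is almost surely infinite. At the critical power we also obtain the long time behaviour.

\begin{theorem}[No collapse at the critical power]\label{thm:critical}
Let $\gamma>0$, $\lambda\in\R$ and $p=5$. For every $M<\infty$ there is $c_M>0$ such that
\[
\sup_{\|f\|^2\le M}\E\exp\Big(c_M\int_0^\infty\|u_t\|_{L^{10}}^5\,dt\Big)\le2 .
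\]
For every $f\in L^2$ there is an $L^2$-valued random variable $u_+$ such that $\|u_t-U_{t,0}u_+\|\to0$ almost surely as $t\to\infty$. If $f\in H^1$, the convergence holds in $H^1$.
\end{theorem}

\begin{remark}
Non-commutativity is essential. Suppose that only the term $k=3$ is kept in \eqref{SM}, and let $v$ be a blowing-up solution of the scalar focusing quintic equation. Then $(v(t,x-\sqrt\gamma W^3_t),0)$ is a solution which blows up surely. Note also that the null sets in our theorems may depend on $f$, and that we make no claim for $p>5$.
\end{remark}

For data in $H^1$ the solution is a continuous function of the rough path. Fix $T<\infty$. Let $\mathcal O$ be the set of pairs $(f,\z)\in H^1\times\mathscr C$ for which \eqref{mild}, with $U^\z$ in place of $U$, has a solution in $C([0,T];H^1)$.

\begin{theorem}[Continuity of the It\^o-Lyons map]\label{thm:IL}
Let $2\le p\le5$. The set $\mathcal O$ is open and dense. For $(f,\z)\in\mathcal O$ the solution $\pi(f,\z)$ is unique, and $\pi\colon\mathcal O\to C([0,T];H^1)$ is continuous. For every $f\in H^1$, almost surely $(f,\mathbf B)\in\mathcal O$ and $u=\pi(f,\mathbf B)$.
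\end{theorem}

\begin{corollary}[Wong-Zakai convergence and support]\label{cor:WZ}
Let $2\le p\le5$ and $f\in H^1$, and let $z^n$ be the dyadic piecewise linear interpolations of $\sqrt\gamma W$. Almost surely, $(f,z^n)\in\mathcal O$ for large $n$ and $\pi(f,z^n)\to u$ in $C([0,T];H^1)$. The support of the law of $u$ in this space is the closure of $\{\pi(f,z):z\text{ smooth},\ (f,z)\in\mathcal O\}$.
\end{corollary}

\section{A priori estimates for the linear flow}\label{sec:linear}

\subsection{Product formula and spectral gap}

Let $\boldsymbol\xi=(\xi_1,\dots,\xi_n)\in\R^n$. We put $\xi_0=0$ and
\begin{equation}\label{dj}
d_j(\boldsymbol\xi)=\min\{|\xi_j-\xi_m|:0\le m\le n,\ m\ne j\},\qquad 1\le j\le n .
\end{equation}
By the Leibniz rule, the product $Q^\z_t=R^\z_t(\xi_1)\otimes\dots\otimes R^\z_t(\xi_n)$ solves
\begin{equation}\label{product}
dQ^\z_t=-i\sum_kH_kQ^\z_t\,d\z^k_t,\qquad H_k=\sum_{j=1}^n\xi_j\sigma_k^{(j)},
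\end{equation}
where $\sigma_k^{(j)}$ acts on the $j$-th factor of $(\C^2)^{\otimes n}$. The matrices $H_k$ are Hermitian, so this driver is again anti-symmetric.

\begin{lemma}[Spectral gap]\label{lem:gap}
For all $v\in(\C^2)^{\otimes n}$ and $1\le j\le n$,
\[
\sum_k|H_kv|^2\ge\Big(\frac{d_j(\boldsymbol\xi)}{6\pi n}\Big)^2|v|^2 .
\]
\end{lemma}

\begin{proof}
For a Lipschitz path $z$ we have $\frac d{dt}(Q^z_t)^*v=i(Q^z_t)^*\sum_k\dot z^k_tH_kv$. Since $Q_t^z$ is unitary,
\begin{equation}\label{length}
|Q^z_tv-v|\le\int_0^t|\dot z_s|\,ds\ \Big(\sum_k|H_kv|^2\Big)^{1/2}.
\end{equation}
We construct a short path whose flow is $-I$ at $\xi_j$ and is close to $I$ at the other frequencies. Write $\zeta=\xi_j$ and $d=d_j(\boldsymbol\xi)$. We may assume $d>0$, and we note that $|\zeta|\ge d$. Set
\[
\eps=\frac d{4n|\zeta|},\qquad b=\frac{\pi}{2\eps|\zeta|}=\frac{2\pi n}d,\qquad
\dot z^\pm_t=(\pm\eps\cos2\zeta t,\ \pm\eps\sin2\zeta t,\ 1),\quad 0\le t\le b .
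\]
Then $\sum_k\dot z^{\pm,k}_t\sigma_k=e^{-i\zeta t\sigma_3}(\sigma_3\pm\eps\sigma_1)e^{i\zeta t\sigma_3}$, and differentiation shows that
\[
R^{z^\pm}_t(\xi)=e^{-i\zeta t\sigma_3}e^{-itA_\pm(\xi)},\qquad A_\pm(\xi)=(\xi-\zeta)\sigma_3\pm\eps\xi\sigma_1 .
\]
Let $z$ be the path $z^+$ followed by the time reversal of $z^-$. Its length is at most $3b$, and
\[
R^z_{2b}(\xi)=e^{ibA_-(\xi)}e^{-ibA_+(\xi)} .
\]
At $\xi=\zeta$ this equals $e^{-2ib\eps\zeta\sigma_1}=-I$. Now let $|\xi-\zeta|\ge d$ and $r=((\xi-\zeta)^2+\eps^2\xi^2)^{1/2}$. Since $e^{-ibA_\pm}=\cos(br)I-i\sin(br)A_\pm/r$, we have
\[
|R^z_{2b}(\xi)-I|=|e^{-ibA_+}-e^{-ibA_-}|\le\frac{2\eps|\xi|}{|\xi-\zeta|}\le2\eps\Big(1+\frac{|\zeta|}d\Big)\le\frac1n .
\]
This applies to every $\xi_m$ with $m\neq j$. Hence $|Q^z_{2b}+I|\le1$, so that $|Q^z_{2b}v-v|\ge|v|$. The claim follows from \eqref{length}.
\end{proof}

\begin{corollary}\label{cor:moments}
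There is $c>0$ such that $|\E^hQ_1|\le\prod_{j=1}^ne^{-c\,d_j(\boldsymbol\xi)^2}$ for all $\boldsymbol\xi\in\R^n$ and all shifts $h$.
\end{corollary}

\begin{proof}
Write \eqref{product} in It\^o form under $\PP^h$. The vector $y_t=\E^hQ_tv$ solves
\[
\dot y=-i\sum_k\dot h^kH_ky-\frac\gamma2\sum_kH_k^2y .
\]
By anti-symmetry the first term does not contribute to $\frac d{dt}|y|^2$, which therefore equals $-\gamma\sum_k|H_ky|^2$. We conclude by Lemma \ref{lem:gap}, averaged over $j$, and Gronwall's lemma.
\end{proof}

For two frequencies there is an exact formula. Identities of this kind are classical in the theory of polarization mode dispersion; compare \cite{GM}.

\begin{lemma}\label{lem:frame}
For every $\zeta\in\R$ there is an $(\F_t)$-Brownian motion $\widetilde W$ such that $\widetilde R_t(\xi):=R_t(\zeta)^*R_t(\xi+\zeta)$ is the flow \eqref{RDE} driven by $\sqrt\gamma\,\widetilde W$. Moreover, for $g\in L^2$ and $t>0$,
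\begin{equation}\label{heat}
\E|R_t(D)g(x)|^2=\frac1{\sqrt{6\pi\gamma t}}\int_\R e^{-(x-y)^2/(6\gamma t)}|g(y)|^2dy\qquad\text{for a.e.\ }x .
\end{equation}
\end{lemma}

\begin{proof}
We have $R_t(\zeta)^*\sigma_kR_t(\zeta)=\sum_lO^{kl}_t\sigma_l$ for an adapted process $O$ with values in $SO(3)$. By L\'evy's theorem, the It\^o integrals $\widetilde W^l=\sum_k\int O^{kl}dW^k$ form a Brownian motion. It\^o's formula and $\sum_k\sigma_k^2=3I$ give
\[
d\widetilde R=-i\sqrt\gamma\,\xi\sum_l\sigma_l\widetilde R\,d\widetilde W^l-\tfrac32\gamma\xi^2\widetilde R\,dt,
\]
which is the It\^o form of \eqref{RDE}. It follows that $\E[R_t(\zeta)^*R_t(\xi)]=e^{-3\gamma t(\xi-\zeta)^2/2}I$. This gives \eqref{heat} by Fourier inversion for Schwartz functions, and then for all $g$ by density.
\end{proof}

\subsection{The decay estimate}

\begin{proposition}\label{pro:decay}
Let $n\ge2$ be even, $0\le s<t$, $g\in L^2$ and $Y=R_{t,s}(D)g$. For every shift $h$,
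\begin{equation}\label{Khintchine}
\operatorname*{ess\,sup}_{x\in\R}\E^h|Y(x)|^n\le C(t-s)^{-n/4}\|g\|^n,\qquad
\E^h\|Y\|_{L^n}^n\le C(t-s)^{-(n-2)/4}\|g\|^n .
\end{equation}
Consequently,
\begin{equation}\label{decay}
\E^h\|U_{t,s}g\|_{L^{2p}}^p\le C(t-s)^{-(p-1)/4}\|g\|^p .
\end{equation}
The constants do not depend on $h$.
\end{proposition}

\begin{proof}
Time translation and Brownian scaling map shifts to shifts, so we may take $(s,t)=(0,1)$. By Fatou's lemma we may assume that $\hat g$ has compact support.

Insert $Y(x)=(2\pi)^{-1/2}\int e^{ix\xi}R_1(\xi)\hat g(\xi)d\xi$ into $|Y(x)|^n$ and expand in components. The random factor in each term is a product of one entry of each of $R_1(\xi_1),\dots,R_1(\xi_n)$, half of them conjugated. The conjugate of an entry of a matrix in $SU(2)$ is, up to sign, another entry. The random factor is thus an entry of $Q_1$, up to sign. By Corollary \ref{cor:moments}, both $\E^h|Y(x)|^n$ and $\E^h\|Y\|^n_{L^n}$ are at most
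\begin{equation}\label{int}
C\int\prod_{j=1}^ne^{-c\,d_j(\boldsymbol\xi)^2}|\hat g(\xi_j)| .
\end{equation}
In the first case the integral is over $\R^n$. In the second it is over the hyperplane $\xi_1+\dots+\xi_{n/2}=\xi_{n/2+1}+\dots+\xi_n$, parametrized by $\xi_1,\dots,\xi_{n-1}$.

Let $a_l=\|\hat g\|_{L^2(l,l+1)}$. For $\mathbf l\in\Z^n$, the integral of $\prod_j|\hat g(\xi_j)|$ over the region where $\xi_j\in[l_j,l_j+1)$ for all $j$ is at most $\prod_ja_{l_j}$ in both cases. On the hyperplane, this follows by first applying the Cauchy-Schwarz inequality in $\xi_1$ to the factors $j=1$ and $j=n$. In the same region $d_j(\boldsymbol\xi)\ge d_j(\mathbf l)-1$, so that $d_j(\boldsymbol\xi)^2\ge\frac12d_j(\mathbf l)^2-1$. By Lemma \ref{lem:sum}, the quantity \eqref{int} is therefore at most $C\|a\|_{\ell^2}^n=C\|g\|^n$. This proves \eqref{Khintchine}.

H\"older's inequality between $n=2$ and $n=10$ extends the second bound in \eqref{Khintchine} to the exponent $2p\in[2,10]$. We apply it to $e^{i(t-s)\dd^2}g$, and obtain \eqref{decay} from Jensen's inequality.
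\end{proof}

\subsection{The $L^5(0,\infty;L^{10})$-estimate}

In this subsection $p=5$. The right hand side of \eqref{decay} then just fails to be integrable, and we have to use the dispersion of $e^{it\dd^2}$ as well. For $f\in L^2$, $t>0$ and $j\in\Z$, define
\[
a_f(t)=\sup_{y\in\R}\int_y^{y+\sqrt t}|e^{it\dd^2}f|^2dx,\qquad
b_j(f)=\Big(\int_{2^j}^{2^{j+1}}a_f(t)^2\,\frac{dt}t\Big)^{1/2}.
\]
The function $a_f$ is continuous, and both quantities are at most $\|f\|^2$.

\begin{lemma}\label{lem:local}
For $t>0$ we have $\E\|U_{t,0}f\|_{L^{10}}^5\le Ct^{-1}a_f(t)^2\|f\|$.
\end{lemma}

\begin{proof}
By scaling we may take $t=1$. Let $g_l=\one_{[l,l+1)}e^{i\dd^2}f$ and $Y_l=R_1(D)g_l$, so that $U_{1,0}f=\sum_{l\in\Z}Y_l$. By \eqref{heat} and \eqref{Khintchine}, for a.e.\ $x$,
\[
\|Y_l(x)\|_{L^2(\Omega)}\le Ce^{-c(x-l)^2}\|g_l\|,\qquad\|Y_l(x)\|_{L^{12}(\Omega)}\le C\|g_l\| .
\]
By interpolation, the first bound also holds in $L^{10}(\Omega)$ with a smaller $c$. Therefore
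\[
\E\|U_{1,0}f\|_{L^{10}}^{10}\le C\int_\R\Big(\sum_le^{-c(x-l)^2}\|g_l\|\Big)^{10}dx\le C\sum_l\|g_l\|^{10}\le Ca_f(1)^4\|f\|^2 ,
\]
and Jensen's inequality gives the claim.
\end{proof}

\begin{lemma}\label{lem:dyadic}
We have $\sum_{j\in\Z}b_j(f)\le C\|f\|^2$.
\end{lemma}

\begin{proof}
We use a Cotlar-Stein argument. For $j$ in a finite set, take any $t_j\in[2^j,2^{j+1}]$ and any interval $I_j$ of length $\sqrt{t_j}$. Let $P_j$ be the orthogonal projection $e^{-it_j\dd^2}\one_{I_j}e^{it_j\dd^2}$. The kernel of $e^{it\dd^2}$ has modulus $(4\pi|t|)^{-1/2}$, so
\[
\|P_jP_l\|_{L^2\to L^2}\le\min\big\{1,\ |t_j-t_l|^{-1/2}(t_jt_l)^{1/4}\big\}\le C2^{-|j-l|/4}.
\]
Schur's test gives $\|\sum_jP_jf\|^2\le C\sum_j\|P_jf\|^2$. Since $\sum_j\|P_jf\|^2=\langle\sum_jP_jf,f\rangle$, we obtain $\sum_j\|P_jf\|^2\le C\|f\|^2$. Taking the supremum over all choices yields $\sum_j\sup_{[2^j,2^{j+1}]}a_f\le C\|f\|^2$.
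\end{proof}

We measure the size of the linear evolution by the seminorm
\[
N(f)=\E\|U_{\cdot,0}f\|_{S(0,\infty)} .
\]

\begin{theorem}[Critical Strichartz estimate]\label{thm:strichartz}
There is $C_0$ such that for $f\in L^2$ and $l\in\Z\cup\{\infty\}$,
\begin{equation}\label{refined}
\E\|U_{\cdot,0}f\|_{S(0,2^l)}^5\le C_0\|f\|^3\sup_{j<l}b_j(f)\le C_0\|f\|^5 .
\end{equation}
Moreover,
\begin{equation}\label{Linfty}
N(f)^5\le C\|f\|\int_0^\infty\|e^{it\dd^2}f\|_{L^\infty}^4\,dt .
\end{equation}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:local}, the left hand side of \eqref{refined} is at most $C\|f\|\sum_{j<l}b_j(f)^2$. Now apply Lemma \ref{lem:dyadic}. For \eqref{Linfty}, insert $a_f(t)\le\sqrt t\,\|e^{it\dd^2}f\|^2_{L^\infty}$ in Lemma \ref{lem:local}.
\end{proof}

\section{Application to existence and uniqueness}\label{sec:existence}

Let $h$ be a shift and $0\le a<b\le\infty$. We call $K$ a \emph{Strichartz constant} for $(h,a,b)$ if
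\[
\E^h\|U_{\cdot,s}g\|_{S(s,b)}\le K\|g\|\qquad\text{for all }s\in[a,b)\text{ and }g\in L^2 .
\]
In that case, for every progressively measurable process $\Phi$ with values in $L^2$,
\begin{equation}\label{duhamel}
\E^h\Big\|\int_a^\cdot U_{\cdot,s}\Phi_s\,ds\Big\|_{S(a,b)}\le\int_a^b\E^h\|U_{\cdot,s}\Phi_s\|_{S(s,b)}\,ds\le K\,\E^h\int_a^b\|\Phi_s\|\,ds .
\end{equation}
The first step is Minkowski's inequality, and the second uses that $(U_{t,s})_{t\ge s}$ is independent of $\F_s$. By \eqref{decay} for $p<5$ and \eqref{refined} for $p=5$,
\[
K_T=CT^{(5-p)/(4p)}
\]
is a Strichartz constant for $(0,0,T)$. When $p=5$ we allow $T=\infty$ throughout this section, with $K_\infty=C$.

\subsection{Proof of local existence}

\begin{proposition}\label{pro:local}
For every $f\in L^2$ there is a local solution $(u,\tau^*)$ such that $\|u\|_{S(0,\tau^*)}=\infty$ almost surely on $\{\tau^*<\infty\}$. It satisfies $\|u_t\|=\|f\|$ for $t<\tau^*$.
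\end{proposition}

\begin{proof}
For any solution of \eqref{mild}, the path $U_{t,0}^{-1}u_t$ is absolutely continuous in $L^2$ with derivative $iU_{t,0}^{-1}F(u_t)$. Hence $\frac d{dt}\|u_t\|^2=2\operatorname{Re}\langle iF(u_t),u_t\rangle=0$.

Let $\chi\colon\R_+\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\delta_0>0$ put $\chi_u(t)=\chi(\|u\|_{S(0,t)}/\delta_0)$. We claim that
\[
\|\chi_uF(u)-\chi_vF(v)\|_{L^1(0,1;L^2)}\le C\delta_0^{p-1}\|u-v\|_{S(0,1)} .
\]
Let $t_u,t_v$ be the first times at which the respective norms reach $2\delta_0$, or $1$ if there is no such time. Say $t_u\le t_v$. The difference equals $\chi_u(F(u)-F(v))+(\chi_u-\chi_v)F(v)$. The first term vanishes after $t_u$, the second vanishes after $t_v$, and $|\chi_u-\chi_v|\le\|u-v\|_{S(0,1)}/\delta_0$. The claim thus follows from \eqref{F}.

By \eqref{duhamel} we can fix $\delta_0$, independently of $f$, so that
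\[
u\mapsto U_{\cdot,0}f+i\int_0^\cdot U_{\cdot,s}\chi_u(s)F(u_s)\,ds
\]
is a contraction on the progressively measurable elements of $L^1(\Omega;S(0,1))$. Its fixed point is continuous in $L^2$ and solves \eqref{mild} up to the time $\tau_1=1\wedge\inf\{t:\|u\|_{S(0,t)}=\delta_0\}$. As the almost sure limit of the Picard iterates, it is a measurable function of $(f,W)$.

We restart from $u_{\tau_1}$ with the Brownian motion $W_{\tau_1+\cdot}-W_{\tau_1}$, and so on. This gives stopping times $\tau_j\uparrow\tau^*$. If $\tau^*<\infty$, then all but finitely many steps are shorter than $1$, and each such step adds $\delta_0^p$ to $\|u\|_S^p$.
\end{proof}

We call $u$ the \emph{maximal solution}, and write
\[
\Sigma_T(f)=\|u\|_{S(0,T\wedge\tau^*)},\qquad\Sigma(f)=\|u\|_{S(0,\tau^*)} .
\]
For finite $T$, the event $\{\Sigma_T(f)<\infty\}$ coincides with $\{T<\tau^*\}$.

\subsection{Proof of uniqueness and stability}

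\begin{lemma}\label{lem:stability}
Let $(u,\tau)$ and $(v,\tau')$ be local solutions with data $f$ and $g$. For $L>0$ let $\varrho_L$ be the minimum of $\tau$, $\tau'$, $T$ and the first time $t$ at which $\|u\|^p_{S(0,t)}+\|v\|^p_{S(0,t)}=L$. Put $y=\E\|U_{\cdot,0}(f-g)\|_{S(0,T)}$. Then
\begin{equation}\label{stab}
\E\big[\|u-v\|_{S(0,\varrho_L)}+\|F(u)-F(v)\|_{L^1(0,\varrho_L;L^2)}\big]\le C_{L,T}\,y .
\end{equation}
Moreover, for every $K>0$,
\begin{equation}\label{perturb}
\PP\big(\Sigma_T(g)\le K,\ \Sigma_T(f)>K+1\big)\le C_{K,T}\,y .
\end{equation}
\end{lemma}

\begin{proof}
Choose $\delta>0$ with $4p|\lambda|K_T\delta^{p-1}\le1$. Let $t_0=0$ and $t_j=\varrho_{j\delta^p}$, and put $y_j=\E\|u-v\|_{S(0,t_j)}<\infty$. Both solutions have norm at most $\delta$ in $S(t_{j-1},t_j)$. Apply \eqref{duhamel} to $\Phi=\one_{[0,t_j)}(F(u)-F(v))$ and use \eqref{F} on each subinterval. This gives
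\[
y_j\le y+\tfrac12(y_1+\dots+y_j).
\]
By induction $y_j\le2^jy$, and \eqref{stab} follows with another use of \eqref{F}.

For \eqref{perturb}, take the maximal solutions and $L=K^p+(K+1)^p+1$. On the event in question we have $\tau'\ge T$, and $\|u\|_{S(0,t)}=K+1$ for some $t<T\wedge\tau$. Then $t\le\varrho_L$, so $\|u-v\|_{S(0,\varrho_L)}\ge1$. We conclude by Markov's inequality.
\end{proof}

Taking $f=g$ shows that every local solution is a restriction of the maximal one. The construction and the uniqueness proof apply without change to $\F_0$-measurable data with bounded norm. As usual, two consequences follow. The law of the maximal solution does not depend on the stochastic basis. The \emph{strong Markov property} holds: if $\tau$ is a stopping time, then on $\{\tau<\tau^*\}$ the conditional law of $u_{\tau+\cdot}$ given $\F_\tau$ is that of the maximal solution with datum $u_\tau$.

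\subsection{Global existence for $p<5$}

\begin{lemma}\label{lem:boot}
Let $K$ be a Strichartz constant for $(h,a,b)$ and let $2|\lambda|K\delta^{p-1}\le1$. If $A\in\F_a$ and $A\subset\{a<\tau^*\}$, then
\[
\PP^h\big(A\cap\{\|u\|_{S(a,b\wedge\tau^*)}>\delta\}\big)\le\frac2\delta\,\E^h\big[\one_A\|U_{\cdot,a}u_a\|_{S(a,b)}\big].
\]
\end{lemma}

\begin{proof}
On $A$, let $\tau$ be the minimum of $b$, $\tau^*$ and the first time $t$ at which $\|u\|_{S(a,t)}=\delta$. Put $y=\E^h[\one_A\|u\|_{S(a,\tau)}]\le\delta$. By \eqref{duhamel} and \eqref{F},
\[
y\le\E^h\big[\one_A\|U_{\cdot,a}u_a\|_{S(a,b)}\big]+|\lambda|K\delta^{p-1}y .
\]
The last term can be absorbed, and the probability to be estimated is at most $y/\delta$.
\end{proof}

Let $p<5$. Fix $\delta<\delta_0$ with $2|\lambda|K_1\delta^{p-1}\le1$, and then $T_0\in(0,1]$ with $K_{T_0}\|f\|\le\delta/4$. Lemma \ref{lem:boot} gives $\PP(\tau_1\ge T_0)\ge\frac12$ for every datum of norm $\|f\|$. By conservation of mass, $\PP(\tau_{j+1}-\tau_j\ge T_0\mid\F_{\tau_j})\ge\frac12$ for all $j$. The conditional Borel-Cantelli lemma yields $\tau^*=\infty$ almost surely.

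\subsection{Continuous dependence and regularity}\label{ssec:reg}

\begin{proof}[Proof of Theorem \ref{thm:global}]
For $p=5$ we show in Proposition \ref{pro:induction} and \eqref{tail} that $\Sigma(f)<\infty$ almost surely, without using the present subsection. Thus $\tau^*=\infty$ and $\Sigma_T(f)<\infty$ in all cases, and only (ii) and (iii) remain.

Let $f_n\to f$. By \eqref{perturb}, the event $\{\Sigma_T(f)\le K,\ \Sigma_T(f_n)\le K+1\}$ has probability close to one if first $K$ and then $n$ are large. On this event $\varrho_L=T$ for $L=K^p+(K+1)^p+1$. So (ii) follows from \eqref{stab} and \eqref{mild}.

Let $f\in H^1$. For $r\neq0$, the translate $v=u(\cdot+r)$ is the solution with datum $f(\cdot+r)$, and the corresponding time $\varrho_L$ does not depend on $r$. By \eqref{stab},
\[
\E\int_0^{\varrho_L}|r|^{-1}\|F(u_t)(\cdot+r)-F(u_t)\|\,dt\le C_{L,T}K_T\|\dd f\| .
\]
As $r\to0$, Fatou's lemma gives $F(u)\in L^1(0,\varrho_L;H^1)$ almost surely. Since $\varrho_L=T$ for large $L$, we obtain $F(u)\in L^1(0,T;H^1)$. Now (iii) follows from \eqref{mild}.
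\end{proof}

\section{The critical power}\label{sec:critical}

In this section $p=5$.

\subsection{Symmetries and concentration}

\begin{lemma}\label{lem:sym}
The law of $\Sigma(f)$ is invariant under the maps
\[
f\mapsto f(\cdot+y),\qquad f\mapsto e^{-i\zeta x}f,\qquad f\mapsto 2^{l/4}f(2^{l/2}\,\cdot),\qquad y,\zeta\in\R,\ l\in\Z .
\]
The first two preserve each $b_j(f)$, and the third replaces $b_j(f)$ by $b_{j+l}(f)$.
\end{lemma}

\begin{proof}
The claims on $b_j$ follow from the symmetries of $e^{it\dd^2}$. Translations commute with \eqref{mild}, and for dilations we use \eqref{scaling}. For modulations, define
\[
(\mathcal G_tg)(x)=R_t(\zeta)^*e^{-i\zeta x-i\zeta^2t}g(x+2\zeta t).
\]
Let $\widetilde U$ be the propagator associated with the Brownian motion $\widetilde W$ of Lemma \ref{lem:frame}. The Fourier transform of $\mathcal G_tU_{t,0}g$ is $e^{-it\xi^2}\widetilde R_t(\xi)\hat g(\xi+\zeta)$. Hence $\mathcal G_tU_{t,0}=\widetilde U_{t,0}\mathcal G_0$, and so $\mathcal G_tU_{t,s}=\widetilde U_{t,s}\mathcal G_s$. Furthermore, $\mathcal G_t$ commutes with $F$ and preserves the norms of $L^2$ and $L^{10}$. Thus $\mathcal G_tu_t$ is the maximal solution with datum $e^{-i\zeta x}f$ and noise $\widetilde W$.
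\end{proof}

In the next statement it matters that $c_1$ does not depend on the mass.

\begin{proposition}\label{pro:inverse}
There is an absolute constant $c_1>0$ with the following property. Let $(f_n)$ be bounded in $L^2$, with $b_0(f_n)\ge\eta>0$. Then suitable translates and modulations of the $f_n$ converge weakly, along a subsequence, to some $\phi$ with $\|\phi\|^2\ge c_1\eta$.
\end{proposition}

\begin{proof}
Let $\varphi(x)=\pi^{-1/4}e^{-x^2/2}$ and $\varphi_t=e^{it\dd^2}\varphi$. For $f\in L^2$ define
\[
Vf(y,\xi)=(2\pi)^{-1/2}\int_\R f(x)e^{-ix\xi}\varphi(x-y)\,dx,\qquad\mu_f=|Vf|^2\,dy\,d\xi .
\]
The measure $\mu_f$ on $\R^2$ has mass $\|f\|^2$. Translations and modulations of $f$ act on it by translations. Since $e^{it\dd^2}$ maps $e^{ix\xi}\varphi(x-y)$ to $e^{ix\xi-it\xi^2}\varphi_t(x-y-2t\xi)$, Plancherel's theorem gives
\[
\int_\R|Vf(y'-2t\xi,\xi)|^2d\xi=\int_\R|e^{it\dd^2}f(x)|^2|\varphi_t(x-y')|^2dx .
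\]
Call a set of the form $\{(y,\xi):|y+2t\xi-x_0|\le1\}$ a \emph{$t$-strip}. We integrate the last identity over $|y'-x_0|\le1$, and use that $|\varphi_t|$ is bounded below on $[-2,2]$ for $t\in[1,2]$. This shows that for each $t\in[1,2]$ there is a $t$-strip $\Gamma_t$ with $\mu_f(\Gamma_t)\ge2c_1a_f(t)$, where $c_1>0$ is absolute.

Let $\|f_n\|^2\le M$ and $E_n=\{t\in[1,2]:a_{f_n}(t)\ge\eta\}$. From $\eta^2\le b_0(f_n)^2\le\eta^2\log2+M^2|E_n|$ we get $|E_n|\ge\eta^2/(4M^2)$. By Lemma \ref{lem:strips}, some closed ball of radius $\rho=\rho(M,\eta)$ has $\mu_{f_n}$-measure at least $c_1\eta$. After translating and modulating $f_n$, this is the ball $B_\rho$ centred at the origin. Let $\phi$ be the weak limit of a subsequence. Then $Vf_n\to V\phi$ pointwise and boundedly, so $\|\phi\|^2\ge\mu_\phi(B_\rho)\ge c_1\eta$.
\end{proof}

\subsection{A dispersing path}

\begin{lemma}\label{lem:disperse}
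There are piecewise linear paths $q^m\colon[0,1]\to\R^3$, starting at $0$, such that $N(R_1^{q^m}(D)g)\to0$ as $m\to\infty$, uniformly for $g$ in compact subsets of $L^2$.
\end{lemma}

\begin{proof}
For $m\ge1$ and $\ell>0$, let $q$ consist of $m$ segments of lengths $2\ell,4\ell,\dots,2^m\ell$, directed alternately along the third and the first axis. A segment of length $r$ along the $k$-th axis has the flow $e^{-ir\xi}\Pi_k^++e^{ir\xi}\Pi_k^-$, where $\Pi_k^\pm=\frac12(I\pm\sigma_k)$. These projections have rank one, and $|\Pi_1^\pm\Pi_3^{\pm}|=2^{-1/2}$ for all choices of signs. Expanding the product of the $m$ flows gives
\[
R^q_1(D)g=\sum_{j=1}^{2^m}A_j\,g(\cdot-\ell n_j),\qquad|A_j|=2^{-(m-1)/2},
\]
where the $n_j$ are the distinct integers $\pm2\pm4\pm\dots\pm2^m$.

Let $g$ be a Schwartz function. For fixed $t$ the translates separate as $\ell\to\infty$, so that
\[
\limsup_{\ell\to\infty}\|e^{it\dd^2}R_1^q(D)g\|_{L^\infty}\le2^{-(m-1)/2}\|e^{it\dd^2}g\|_{L^\infty}.
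\]
The norm on the left is at most $C_{m,g}(1+t)^{-1/2}$, uniformly in $\ell$. By \eqref{Linfty} and the reverse Fatou lemma, $\limsup_{\ell}N(R_1^q(D)g)^5\le C_g4^{-m}$.

A diagonal choice $\ell=\ell_m$ now gives convergence to zero on a countable dense set of Schwartz functions. The maps $g\mapsto N(R_1^{q^m}(D)g)$ are uniformly Lipschitz on $L^2$ by \eqref{refined}, and the claim follows.
\end{proof}

\subsection{Induction on the mass}

For $M\ge0$ consider the property
\begin{equation}\label{PM}\tag{$\mathrm P_M$}
\text{there are }K,\theta>0\text{ such that }\PP(\Sigma(f)\le K)\ge\theta\text{ whenever }\|f\|^2\le M .
\end{equation}
It improves itself. Indeed, the event $\{\Sigma(f)^5>jK^5\}$ equals $\{\tau<\tau^*\}$, where $\tau=\inf\{t<\tau^*:\|u\|_{S(0,t)}^5>jK^5\}$. On this event $\|u\|^5_{S(0,\tau)}=jK^5$ and $\|u_\tau\|=\|f\|$. By the strong Markov property and induction on $j$, property \eqref{PM} implies
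\begin{equation}\label{tail}
\PP\big(\Sigma(f)^5>jK^5\big)\le(1-\theta)^j\qquad\text{for all }j\in\mathbb N\text{ and }\|f\|^2\le M .
\end{equation}

\begin{proposition}\label{pro:induction}
Property \eqref{PM} holds for every $M$.
\end{proposition}

\begin{proof}
Fix $M_0>0$. For $\eta>0$ set
\[
\delta_1=8\big(C_0M_0^{3/2}\eta\big)^{1/5},\qquad\nu=\tfrac12(c_1\eta)^{1/2}.
\]
Since $\delta_1^5$ is proportional to $\eta$ and $\nu$ to $\eta^{1/2}$, we can fix $\eta$ so small that
\begin{equation}\label{eta}
\delta_1\le1,\qquad2|\lambda|K_\infty\delta_1^4\le1,\qquad|\lambda|\delta_1^5\le\nu/2 .
\end{equation}
Property $(\mathrm P_0)$ is trivial. It therefore suffices to prove \eqref{PM} for $M\le M_0$, assuming $(\mathrm P_{M'})$ for $M'=\max(M-\nu^2,0)$.

By \eqref{tail} for $M'$, there is $K$ such that $\PP(\Sigma(v)\le K)\ge\frac34$ whenever $\|v\|^2\le M'$. By \eqref{perturb} there is then $\kappa>0$ such that, for deterministic $v,w\in L^2$,
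\begin{equation}\label{good}
\|v\|^2\le M',\quad N(w)\le\kappa\qquad\Longrightarrow\qquad\PP\big(\Sigma(v+w)\le K+1\big)\ge\tfrac12 .
\end{equation}
Suppose that \eqref{PM} fails. Then there are $f_n$, $n\ge2$, with
\begin{equation}\label{bad}
\|f_n\|^2\le M,\qquad\PP(\Sigma(f_n)\le n)<1/n .
\end{equation}
We will show that the solution reaches a state $v+w$ as in \eqref{good}, with probability bounded below in $n$.

\medskip\noindent\textbf{Step 1: the first concentrating scale.}
By Lemma \ref{lem:boot} and \eqref{refined}, for $\|f\|^2\le M_0$ and $l\in\Z\cup\{\infty\}$,
\begin{equation}\label{small}
\sup_{j<l}b_j(f)\le\eta\qquad\Longrightarrow\qquad\PP\big(\Sigma_{2^l}(f)\le\delta_1\big)\ge\tfrac34 .
\end{equation}
Comparing the case $l=\infty$ with \eqref{bad}, we see that $b_j(f_n)>\eta$ for some $j$. By Lemma \ref{lem:dyadic} there is a least such $j$, and by Lemma \ref{lem:sym} we may assume that it is $0$. Using Proposition \ref{pro:inverse} and Lemma \ref{lem:sym} again, we may also assume that $f_n\rightharpoonup\phi$ along a subsequence, with $\|\phi\|\ge2\nu$. Put $\psi=\phi/\|\phi\|$. For large $n$ in this subsequence,
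\begin{equation}\label{bubble}
|\langle f_n,\psi\rangle|\ge\tfrac74\nu .
\end{equation}

Fix such an $n$, and let $u$ be the maximal solution with datum $f_n$. Define
\[
A_t=\{\Sigma_t(f_n)\le\delta_1\}\in\F_t,\qquad\Phi_t=\one_{A_t}F(u_t).
\]
The events $A_t$ decrease in $t$, and $A_t\subset\{t<\tau^*\}$. We have $\PP(A_1)\ge\frac34$ by \eqref{small}, and $\int_0^\infty\|\Phi_s\|ds\le|\lambda|\delta_1^5$ by \eqref{F}. Averaging over $T\in[\frac12,1]$, we find a deterministic time $T=T_n$ in this interval such that
\begin{equation}\label{goodT}
\int_0^T(T-s)^{-1/5}\,\E\|\Phi_s\|\,ds\le3|\lambda| .
\end{equation}

\medskip\noindent\textbf{Step 2: the shift.}
The set $\{U_{t,0}\psi:t\in[\frac12,1]\}$ is almost surely a compact subset of the unit sphere of $L^2$. By Lemma \ref{lem:disperse} and dominated convergence, there is a piecewise linear path $q$, independent of $n$, such that
\begin{equation}\label{q}
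\E\sup_{t\in[1/2,1]}N\big(R^q_1(D)U_{t,0}\psi\big)\le\frac{\kappa}{16\sqrt{M_0}} .
\end{equation}
Let $L=\|\dot q\|_{L^\infty}$. For $\eps\in(0,\frac12)$ put $T'=T+\eps$. Let $h$ be the shift which vanishes on $[0,T]$, equals $q_{(t-T)/\eps}$ on $[T,T']$, and is constant afterwards. Note that $\PP^h=\PP$ on $\F_T$.

Under $\PP^h$, the path $r\mapsto\sqrt\gamma(W_{T+\eps r}-W_T)$ on $[0,1]$ has the law of $q+\sqrt{\gamma\eps}\,B$, where $B$ is a Brownian motion. This law does not depend on $T$. As $\eps\to0$, the Stratonovich lift of $q+\sqrt{\gamma\eps}\,B$ converges to $q$ by (R2). Hence, by (R1) and dominated convergence,
\[
\E^h\big\|\big(U_{T',T}-R^q_1(D)\big)U_{T,0}\psi\big\|^2\le\int_\R\E^h\big|e^{-i\eps\xi^2}R_{T',T}(\xi)-R^q_1(\xi)\big|^2\,|\hat\psi(\xi)|^2d\xi\longrightarrow0
\]
as $\eps\to0$, uniformly in $n$. Put $\psi'=U_{T',0}\psi$ and recall that $N\le C\|\cdot\|$. Together with \eqref{q} and Markov's inequality, this gives
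\begin{equation}\label{event1}
\PP^h\big(\sqrt{M_0}\,N(\psi')>\kappa\big)\le\tfrac18
\end{equation}
for all $\eps$ below a threshold independent of $n$.

\medskip\noindent\textbf{Step 3: the nonlinearity during the shift.}
We first find a Strichartz constant for $(h,T,T')$. Let $s\in[T,T')$. On $[s,s+\eps^2]$ we have $\int|\dot h|^2\le L^2$, so we use \eqref{CM} and \eqref{refined} there. On $[s+\eps^2,s+\eps]$ we use \eqref{decay}, which is uniform in $h$. This yields the Strichartz constant
\[
K^\eps=Ce^{L^2/(2\gamma)}+C\big(\log\tfrac1\eps\big)^{1/5}.
\]
Next, for $0\le s<T$ and $g\in L^2$, estimate \eqref{decay} gives
\[
\E^h\|U_{\cdot,s}g\|_{S(T,T')}\le C\eps^{1/5}(T-s)^{-1/5}\|g\| .
\]
On $A_T$ we have $U_{t,T}u_T=U_{t,0}f_n+i\int_0^TU_{t,s}\Phi_s\,ds$. Arguing as in \eqref{duhamel} and using \eqref{goodT}, we obtain
\[
\E^h\big[\one_{A_T}\|U_{\cdot,T}u_T\|_{S(T,T')}\big]\le C\eps^{1/5}\big(\sqrt{M_0}+1\big).
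\]
For small $\eps$ we have $2|\lambda|K^\eps\eps^{2/5}\le1$. Lemma \ref{lem:boot} then applies with $\delta=\eps^{1/10}$, and
\begin{equation}\label{event2}
\PP^h\big(A_T\cap\{\|u\|_{S(T,T'\wedge\tau^*)}>\eps^{1/10}\}\big)\le C\eps^{1/10}\big(\sqrt{M_0}+1\big)\le\tfrac18 .
\end{equation}
We now fix $\eps$, independently of $n$, so that \eqref{event1} and \eqref{event2} hold and $|\lambda|\eps^{1/2}\le\nu/4$.

\medskip\noindent\textbf{Step 4: conclusion.}
Consider the event
\[
\mathcal E=A_T\cap\big\{\|u\|_{S(T,T'\wedge\tau^*)}\le\eps^{1/10}\big\}\cap\big\{\sqrt{M_0}\,N(\psi')\le\kappa\big\}\in\F_{T'} .
\]
Since $\PP^h(A_T)=\PP(A_T)\ge\frac34$, we have $\PP^h(\mathcal E)\ge\frac12$. By \eqref{CM}, it follows that $\PP(\mathcal E)\ge\frac14e^{-L^2/(\gamma\eps)}$.

On $\mathcal E$ we have $T'<\tau^*$ and $\|u\|_{S(0,T')}\le2$. Moreover, by \eqref{F} and \eqref{eta},
\[
\|u_{T'}-U_{T',0}f_n\|\le|\lambda|\big(\delta_1^5+\eps^{1/2}\big)\le\tfrac34\nu .
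\]
Since $U_{T',0}$ is unitary, \eqref{bubble} implies $|\langle u_{T'},\psi'\rangle|\ge\nu$. Write $u_{T'}=v+w$ with $w=\langle u_{T'},\psi'\rangle\psi'$. Then
\[
\|v\|^2=\|f_n\|^2-|\langle u_{T'},\psi'\rangle|^2\le M-\nu^2,\qquad N(w)\le\sqrt{M_0}\,N(\psi')\le\kappa .
\]
The Markov property at time $T'$ and \eqref{good} now give
\[
\PP\big(\Sigma(f_n)\le K+3\big)\ge\tfrac18e^{-L^2/(\gamma\eps)} .
\]
The numbers $K$, $L$ and $\eps$ do not depend on $n$. This contradicts \eqref{bad}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:critical}]
By Proposition \ref{pro:induction}, estimate \eqref{tail} holds for every $M$. Hence $\Sigma(f)<\infty$ and $\tau^*=\infty$ almost surely, and the exponential bound holds for small $c_M$. By \eqref{F} we have $F(u)\in L^1(\R_+;L^2)$ almost surely. Set
\[
u_+=f+i\int_0^\infty U_{s,0}^{-1}F(u_s)\,ds .
\]
Then $\|u_t-U_{t,0}u_+\|\le\int_t^\infty\|F(u_s)\|\,ds\to0$. If $f\in H^1$, the argument of Section \ref{ssec:reg} with $T=\infty$ gives $F(u)\in L^1(\R_+;H^1)$, and the same bound holds in $H^1$.
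\end{proof}

\section{Continuity of the It\^o-Lyons map}\label{sec:WZ}

\begin{proof}[Proof of Theorem \ref{thm:IL}]
For $p\ge2$ the map $F$ is Lipschitz on bounded subsets of $H^1$, and $U^\z$ is unitary on $H^1$ for every $\z$. Picard iteration thus gives, for every $(f,\z)$, a unique solution in $H^1$, which continues as long as its norm stays bounded.

Let $(f,\z)\in\mathcal O$ with solution $u$. Let $(f^n,\z^n)\to(f,\z)$, with local solutions $u^n$. Then
\[
u^n_t-u_t=r^n_t+i\int_0^tU^{\z^n}_{t,s}\big(F(u^n_s)-F(u_s)\big)ds,
\]
where
\[
r^n_t=U^{\z^n}_{t,0}f^n-U^\z_{t,0}f+i\int_0^t\big(U^{\z^n}_{t,s}-U^\z_{t,s}\big)F(u_s)\,ds .
\]
The set $\{F(u_s):s\le T\}$ is compact in $H^1$, so the joint continuity of $U$ gives $r^n\to0$ in $C([0,T];H^1)$. As long as $\|u^n-u\|_{H^1}\le1$, Gronwall's lemma yields
\[
\|u^n_t-u_t\|_{H^1}\le e^{C(u)T}\sup_{s\le T}\|r^n_s\|_{H^1}.
\]
For large $n$ the right hand side is less than $1$. Hence $u^n$ exists on $[0,T]$ and converges to $u$. This shows that $\mathcal O$ is open and that $\pi$ is continuous.

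By Theorem \ref{thm:global}(iii), for every $f\in H^1$ we have $(f,\mathbf B)\in\mathcal O$ and $u=\pi(f,\mathbf B)$ almost surely. The law of $\mathbf B$ has full support, so $\mathcal O$ is dense.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:WZ}]
The section $\mathcal O_f=\{\z:(f,\z)\in\mathcal O\}$ is open and has full measure, and $\pi(f,\cdot)$ is continuous on it. The first claim follows because $z^n\to\mathbf B$ almost surely. Smooth paths are dense in $\mathcal O_f$, so $u$ lies almost surely in the stated closure. Conversely, let $z\in\mathcal O_f$ be smooth. The preimage of an open neighbourhood of $\pi(f,z)$ is open and non-empty, so it has positive probability by (R3).
\end{proof}

\appendix
\section{Two combinatorial lemmas}\label{app}

\begin{lemma}\label{lem:sum}
Let $n\ge1$ and $c>0$, and let $d_j$ be as in \eqref{dj}. For every non-negative $a\in\ell^2(\Z)$,
\[
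\sum_{\mathbf l\in\Z^n}\prod_{j=1}^na_{l_j}e^{-c\,d_j(\mathbf l)^2}\le C_{n,c}\|a\|_{\ell^2}^n .
\]
\end{lemma}

\begin{proof}
With $l_0=0$ we have $e^{-cd_j(\mathbf l)^2}\le\sum_{m\ne j}e^{-c(l_j-l_m)^2}$. So it suffices to bound
\[
\sum_{\mathbf l\in\Z^n}\prod_{j=1}^na_{l_j}e^{-c(l_j-l_{m(j)})^2}
\]
for each map $m\colon\{1,\dots,n\}\to\{0,\dots,n\}$ without fixed points. Consider the graph on $\{0,\dots,n\}$ with edges $\{j,m(j)\}$. The sum factorizes over its connected components. In each component we keep one Gaussian factor for each edge of a spanning tree, and bound the other Gaussian factors by $1$.

In the component of $0$, we bound each $a_{l_j}$ by $\|a\|_{\ell^2}$ and sum from the leaves towards $0$. Any other component has at least two vertices, so its tree contains an edge $\{j,j'\}$. We bound the factors $a$ at the remaining vertices by $\|a\|_{\ell^2}$ and sum from the leaves towards this edge. What is left is $\sum_{l,l'}a_la_{l'}e^{-c(l-l')^2}\le C\|a\|^2_{\ell^2}$.
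\end{proof}

Recall that a $t$-strip is a set of the form $\{(y,\xi)\in\R^2:|y+2t\xi-x_0|\le1\}$.

\begin{lemma}\label{lem:strips}
Given $M,\beta,\vartheta>0$, there is $\rho<\infty$ with the following property. Let $\mu$ be a Borel measure on $\R^2$ of mass at most $M$, and let $E\subset[1,2]$ have Lebesgue measure at least $\vartheta$. Suppose that for each $t\in E$ there is a $t$-strip $\Gamma_t$ with $\mu(\Gamma_t)\ge\beta$. Then some Borel set of diameter at most $\rho$ has $\mu$-measure at least $\beta/2$.
\end{lemma}

\begin{proof}
Let $m=\lceil4M/\beta\rceil$. Select strips $\Gamma_t$, $t\in E$, one at a time, as long as one can be found which adds mass at least $\beta/4$ to the union. This stops after at most $m$ steps. The union $A$ satisfies $\mu(\Gamma_t\setminus A)<\beta/4$ for all $t\in E$.

Remove from $E$ the points within distance $\vartheta/(4m)$ of the selected times. The remaining set $E'$ has measure at least $\vartheta/2$. Repeat the selection afresh in $E'$, and call the new union $A'$. Then
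\[
\mu(\Gamma_t\cap A\cap A')\ge\beta/2\qquad\text{for all }t\in E' .
\]
Times from the two selections are at least $\vartheta/(4m)$ apart. So $A\cap A'$ is a union of at most $m^2$ parallelograms, each of diameter at most some $\rho_1=\rho_1(m,\vartheta)$. Pick a point $(y_j,\xi_j)$ in each of them. If $\Gamma_t$ meets the $j$-th and the $l$-th parallelogram, then
\[
|y_j-y_l+2t(\xi_j-\xi_l)|\le\rho_2:=2+10\rho_1 .
\]
If $|\xi_j-\xi_l|>\rho_3:=4m^4\rho_2/\vartheta$, this confines $t$ to an interval of length less than $\vartheta/(4m^4)$. There are at most $m^4$ such intervals, so some $t\in E'$ lies in none of them. For this $t$, any two parallelograms which meet $\Gamma_t$ satisfy $|\xi_j-\xi_l|\le\rho_3$, and hence $|y_j-y_l|\le\rho_2+4\rho_3$. Thus $\Gamma_t\cap A\cap A'$ has diameter at most $\rho:=2\rho_1+\rho_2+5\rho_3$.
\end{proof}

\end{document}
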